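\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}{Corollary}
\renewcommand{\thecoralph}{\Alph{coralph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\An}{An}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pp}{\mathbin{\square}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Joyal's $\Theta$-categories as a model of higher categories}
\author{Claude}
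\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1997 Joyal proposed to define weak higher categories as presheaves on the cell category $\Theta$ in which every inner horn has a filler. We determine the homotopy theory of this definition in every dimension $n\le\infty$. We show that Joyal's $\Theta_n$-categories are the fibrant objects of a cartesian model structure, and that Ara's $n$-quasi-categories are exactly those in which the special outer horns can be filled as well. As an application, once the equivalences are inverted, Joyal's definition agrees with the standard models, including saturated $n$-complicial sets.
\end{abstract}

\maketitle

\section*{Introduction}

The theory of $(\infty,1)$-categories owes much of its reach to a very short definition: a quasi-category is a simplicial set in which inner horns can be filled. What makes this definition usable is a theorem of Joyal. Quasi-categories are the fibrant objects of a cartesian model structure, so that one can do homotopy theory by attaching horns.

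In 1997 Joyal proposed the same definition for higher categories \cite{Joy97}. He introduced the cell category $\Theta$, singled out its inner faces, and called a presheaf on $\Theta$ a \emph{$\Theta$-category} if all inner horns in it have fillers. This is one of the ten definitions in Leinster's survey \cite{Lei02}. The category $\Theta$ and its truncations $\Theta_n$ have since become standard tools, through Rezk's $\Theta_n$-spaces \cite{Rez10} and Ara's $n$-quasi-categories \cite{Ara14}. However, both of these are defined as the local objects of a Bousfield localization, with no reference to horns. To our knowledge, the definition for which $\Theta$ was invented has not been compared with any standard model beyond dimension $2$.

Our starting point is the work of Ozornova and Rovelli \cite{OR20} on another horn-filling model, saturated $n$-complicial sets. They show that the nerve respects suspensions and wedges up to inner anodyne extensions, and deduce that certain relations encoding composition and invertibility hold in that model. This was a step towards a comparison, which Loubaton has since established \cite{Lou22}. In this article we use suspensions and wedges to control all the horns of $\Theta_n$, and we obtain the comparison for Joyal's definition.

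In Section~\ref{sec:SpineResults} we relate inner horns to spines, which encode composition. The following result will appear as Theorem~\ref{thm:model}.

\begin{thmalph}\label{A}
Let $1\le n\le\infty$. There is a cartesian model structure on $\Theta_n$-sets whose cofibrations are the monomorphisms and whose fibrant objects are precisely Joyal's $\Theta_n$-categories. It coincides with the model structure generated by the spine inclusions, and it presents the Segal $\Theta_n$-spaces whose underlying Segal space is complete.
\end{thmalph}

Thus inner horns account exactly for the relations that encode composition. For $n\ge2$ they do not account for invertibility. The model structure generated by the spines was proposed by Cisinski and Joyal, and Ara \cite{Ara14} and Gindi \cite{Gin12} observed that it does not identify the walking $2$-isomorphism with the $1$-cell; compare \cite[Corollary C]{OR20}. Ara's $n$-quasi-categories are obtained by imposing such identifications.

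In Section~\ref{sec:EqResults} we show that these identifications also amount to a horn-filling condition. An outer horn is obtained by deleting a leaf from a tree, and it is \emph{special} if the cells carried by that leaf are invertible. The following will appear as Theorem~\ref{thm:special}.

\begin{thmalph}\label{B}
Let $1\le n\le\infty$. A $\Theta_n$-set is an $n$-quasi-category if and only if it has fillers for all inner horns and all special outer horns.
\end{thmalph}

By an \emph{equivalence} we mean a weak equivalence of Ara's model structure. Together with Loubaton's theorem we obtain the following, which will appear as Corollary~\ref{cor:complicial}.

\begin{coralph}
Let $1\le n\le\infty$. The localization of the category of $\Theta_n$-categories at the equivalences is the $\infty$-category of $(\infty,n)$-categories, and hence agrees with that of saturated $n$-complicial sets.
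\end{coralph}

Finally, for finite $n$, a \emph{weak $n$-category} in the sense of Joyal is a $\Theta_n$-category in which inner horns on trees of height $n$ have unique fillers \cite[Definition J]{Lei02}. The following will appear as Theorem~\ref{thm:truncated}.

\begin{thmalph}\label{C}
Let $1\le n<\infty$. The localization of the category of Joyal's weak $n$-categories at the equivalences is the $\infty$-category of $(n,n)$-categories.
\end{thmalph}

For $n=1$ these statements are classical, and we use that case throughout. For $n=2$, Oury \cite{Our10} introduced horns with several missing faces and studied their products. Building on this, Maehara \cite{Mae20} characterized $2$-quasi-categories by inner horns, with one or several missing faces, together with a family of equivalence extensions. He also used special outer horns in \cite{Mae21}. This is the closest earlier work. Campbell \cite{Cam20} compared truncated $2$-quasi-categories with bicategories.

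Our labelled simplicial sets are a variant of Rezk's intertwining functor and Oury's box product. Gindi \cite{Gin21} extended the latter to general wreath products and treated the analogues of our wide horns of depth $0$. The cancellation property that lets us pass from Oury's horns to Joyal's was proved for simplicial sets by Stevenson \cite{Ste18a}.

\tableofcontents

\section{Background on $\Theta_n$-sets}

We assume familiarity with model categories and quasi-categories. Throughout, $1\le n\le\infty$, with the convention $\infty-1=\infty$.

A class of maps is \emph{saturated} if it is closed under pushouts, transfinite compositions and retracts. A class of monomorphisms has \emph{right cancellation} if it contains a monomorphism $v$ whenever it contains $u$ and $vu$. We write $f\pp g$ for the pushout-product, $\partial^m$ for the inclusion $\partial\Delta^m\subset\Delta^m$, $\lambda^m_k$ for the inclusion $\Lambda^m_k\subset\Delta^m$, and $I_m\subset\Delta^m$ for the spine. The nerve of the contractible groupoid on $r+1$ objects is $J^r$, and $J=J^1$.

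\begin{thm}[{\cite{Joy02,Joy08}, \cite[Lemma 3.5]{JT07}}]\label{thm:joyal}
The following hold in simplicial sets.
\begin{enumerate}[leftmargin=*]
\item Inner anodyne maps include the spine inclusions and are closed under pushout-product with monomorphisms. A saturated class of monomorphisms with right cancellation that contains the spine inclusions contains all inner anodyne maps.
\item The Joyal model structure is cartesian. The fibrations between quasi-categories are the inner fibrations with the right lifting property against $\{0\}\subset J$.
\item For a quasi-category $Q$, the map $\Map(J,Q)\to\Map(\Delta^1,Q)$ is the inclusion of the components of the invertible edges. A natural transformation is invertible if its components are.
\item For $m\ge2$, a lifting problem of $\lambda^m_0$ against an inner fibration of quasi-categories has a solution if the edge $01$ is sent to an invertible edge.
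\end{enumerate}
\end{thm}

We use the description of Joyal's categories as iterated wreath products.

\begin{defn}
The category $\Theta_0$ is terminal, with object $*$. An object of $\Theta_n$ is a list $\theta=[m;\theta_1,\dots,\theta_m]$ with $m\ge0$ and $\theta_i\in\Theta_{n-1}$. A morphism $[l;\varphi_1,\dots,\varphi_l]\to\theta$ consists of a map $\alpha\colon[l]\to[m]$ in $\Delta$ and of maps $f_{it}\colon\varphi_t\to\theta_i$ for $\alpha(t-1)<i\le\alpha(t)$. We identify $*$ with the terminal object $[0]$, and $\Theta_\infty=\Theta$ is the union of the $\Theta_n$.

We regard $\theta$ as the planar tree with root branches $\theta_1,\dots,\theta_m$. It has a \emph{height}, which is at most $n$, and a \emph{dimension} $\dim\theta=m+\sum\dim\theta_i$. A \emph{$\Theta_n$-set} is a presheaf of sets on $\Theta_n$. Its elements are called \emph{cells}, and those of shape $*$ are its \emph{objects}.
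\end{defn}

The category $\Theta_n$ is an elegant Reedy category \cite{Ber02,BR13}. A morphism is a \emph{degeneracy} if $\alpha$ is surjective and all $f_{it}$ are degeneracies, and the \emph{faces} are the monomorphisms. Every cell of a $\Theta_n$-set is uniquely a degeneracy of a non-degenerate cell. Every monomorphism is a relative cell complex of \emph{boundary inclusions} $\partial_\theta\colon\partial\theta\subset\theta$, where $\partial\theta$ consists of the maps to $\theta$ that are not degeneracies.

We regard simplicial sets as $\Theta_n$-sets by restriction along the projection $\Theta_n\to\Delta$. This preserves limits and colimits, and identifies $\Delta^m$ with $[m;*,\dots,*]$.

\begin{defn}
A \emph{wall} in a simplicial set $L$ is a map $L\to\Delta^1$. An $l$-simplex \emph{crosses} the wall \emph{at step $t$} if its vertex $t-1$ is sent to $0$ and its vertex $t$ is sent to $1$. The \emph{standard walls} of $\Delta^m$ are the $m$ surjections onto $\Delta^1$.

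Given finitely many walls in $L$, and a $\Theta_{n-1}$-set $B_i$ for each of them, the \emph{labelled simplicial set} $L[B]=L[B_1,B_2,\dots]$ is the following $\Theta_n$-set. A cell of shape $[l;\varphi_1,\dots,\varphi_l]$ is an $l$-simplex $\alpha$ of $L$ together with a \emph{label} in $B_i(\varphi_t)$ for each wall $i$ that $\alpha$ crosses at step $t$.

Given also monomorphisms $j\colon K\subset L$ and $f_i\colon A_i\subset B_i$, let $j[f]$ be the inclusion into $L[B]$ of the union of $K[B]$ and of the subobjects obtained from $L[B]$ by replacing one $B_i$ with $A_i$. A cell is missing from this union exactly when $\alpha\notin K$, $\alpha$ crosses every wall, and the $i$-th label is outside $A_i$ for every $i$.
\end{defn}

When no walls are specified on $\Delta^m$, we use the standard ones. The \emph{suspension} of $B$ is $\Sigma B=\Delta^1[B]$, and $I_m[B_1,\dots,B_m]$ is the \emph{wedge} $\Sigma B_1\vee\dots\vee\Sigma B_m$. The \emph{discs} are $D_r=\Sigma^r*$. The \emph{spine} $I_\theta\subset\theta$ is defined recursively by $I_\theta=I_m[I_{\theta_1},\dots,I_{\theta_m}]$ and $I_*=*$.

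\begin{rmk}
The following properties can be read off from the description of the cells.
\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item We have $\theta=\Delta^m[\theta_1,\dots,\theta_m]$ and $\partial_\theta=\partial^m[\partial_{\theta_1},\dots,\partial_{\theta_m}]$. Moreover $\Sigma f=\partial^1[f]$.
\item We have $L[B]\times L'[B']=(L\times L')[B,B']$ and $j[f]\pp j'[f']=(j\pp j')[f,f']$.
\item The object $L[B]$ preserves colimits in $L$ and connected colimits in each $B_i$. Consequently, if all variables of $j[f]$ but one are fixed, the values of that variable for which $j[f]$ lies in a given saturated class form a saturated class. The same holds for classes of relative cell complexes.
\item Equip $\Delta^l$ with arbitrary walls, and let $E_t$ be the product of the $B_i$ whose walls it crosses at step $t$. Then $K[B]=K[E_1,\dots,E_l]$ for all $K\subset\Delta^l$. Let $j$ be $\partial^l$ or an inner horn inclusion. Then $j[f]$ is an isomorphism if some wall is constant. Otherwise $j[f]=j[h_1,\dots,h_l]$, where $h_t$ is the pushout-product of the $f_i$ whose walls are crossed at step $t$. The empty pushout-product is $\varnothing\subset*$.
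\item As a function of any one of its variables $U\subset V$, the map $j[f]$ has the form
\[D(V)\amalg_{D(U)}T(U)\to T(V).\]
Here $T(-)$ is a labelled simplicial set, and $D(-)\subset T(-)$ is a finite union of labelled simplicial sets whose intersections are again labelled simplicial sets.
\end{enumerate}
\end{rmk}

For $\theta=[p;a_1,\dots,a_p]$ and $\theta'=[q;b_1,\dots,b_q]$, the product $P=\theta\times\theta'$ is $(\Delta^p\times\Delta^q)[a,b]$. We write $\partial P\subset P$ for $\partial_\theta\pp\partial_{\theta'}$. A maximal simplex of $\Delta^p\times\Delta^q$ is a lattice path. By (L4), the part of $P$ lying over it is representable of dimension $\dim\theta+\dim\theta'$. These subobjects cover $P$ and are called its \emph{shuffles}.

A non-degenerate simplex of $\Delta^p\times\Delta^q$ is \emph{interior} if it surjects onto both factors. It is then a path made of horizontal, vertical and diagonal unit steps. A proper face of a shuffle either lies in $\partial P$ or lies over a path with a diagonal step, and in the latter case it lies in a second shuffle.

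\begin{lem}\label{lem:hyperfaces}
The faces of codimension one, or \emph{hyperfaces}, of $\theta=[m;\theta_1,\dots,\theta_m]$ are the following:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $[m;\theta_1,\dots,\kappa_i,\dots,\theta_m]$, for a hyperface $\kappa_i$ of $\theta_i$;
\item the face $[m-1;\theta_1,\dots,\sigma,\dots,\theta_m]$ over $d^k$, for $0<k<m$ and a shuffle $\sigma$ of $\theta_k\times\theta_{k+1}$;
\item the face over $d^0$ if $\theta_1=*$, and the face over $d^m$ if $\theta_m=*$.
\end{enumerate}
They cover $\partial\theta$, and each proper face of a hyperface lies in a second hyperface.
\end{lem}

\begin{proof}
We use induction on dimension. The listed faces have codimension one, and every tree other than $*$ has at least two of them. For $0<k<m$, the part of $\theta$ over $d^k$ is a union of faces of type (b). For $k=0,m$, it is a face of type (c) or lies in at least two faces of type (a). A proper face over the identity lies in a face of type (a). So the listed faces cover $\partial\theta$, and there are no other hyperfaces.

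Let $x$ be a proper face of a hyperface $\kappa$. If $x$ misses a vertex of $\Delta^m$ that $\kappa$ contains, we conclude by the previous paragraph. Otherwise some label of $x$ is a proper face of the corresponding label of $\kappa$, which is some $\theta_i$, some $\kappa_i$, or a shuffle. In the first case $x$ lies in a face of type (a) other than $\kappa$. The second case follows by induction, and the third from the observation preceding the lemma.
\end{proof}

\begin{defn}[\cite{Joy97,Ber02}]
Hyperfaces of type (b) are \emph{inner}, those of type (c) are \emph{outer}, and one of type (a) is inner or outer according to $\kappa_i$. The \emph{horn} $\Lambda^\kappa\theta\subset\theta$ is the union of all hyperfaces other than $\kappa$. It is inner or outer according to $\kappa$.
\end{defn}

An inner hyperface merges two adjacent branches of the tree, and an outer one deletes a leaf. By Lemma~\ref{lem:hyperfaces}, the only non-degenerate cells missing from $\Lambda^\kappa\theta$ are $\theta$ and $\kappa$. In particular, for $\kappa$ of type (a) the horn inclusion is
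\begin{equation}\label{eq:vertical}
\partial^m[\partial_{\theta_1},\dots,(\Lambda^{\kappa_i}\theta_i\subset\theta_i),\dots,\partial_{\theta_m}].\tag{$*$}
\end{equation}

We now recall Cisinski's construction of model structures. For a set $S$ of monomorphisms, let $\An(S)$ be the smallest saturated class that contains $S$, contains $(\{0\}\subset J)\pp v$ for every monomorphism $v$, and is closed under pushout-product with $\{0,1\}\subset J$.

\begin{thm}[{\cite[\S\S1.3--1.4]{Cis06}, \cite[\S2.4]{Cis19}}]\label{thm:cisinski}
There is a cofibrantly generated model structure $\cM(S)$ on $\Theta_n$-sets whose cofibrations are the monomorphisms. Its fibrant objects, and the fibrations between them, are characterized by the right lifting property against $\An(S)$. A left adjoint out of $\cM(S)$ that preserves cofibrations and sends $\An(S)$ to weak equivalences is left Quillen.
\end{thm}

The maps $J^r\to*$ are trivial fibrations. It follows that $\cM(S)$ is the model structure \emph{generated by $S$}: its weak equivalences form the smallest localizer containing $S$. It also follows that, for fibrant $X$, the Kan complex $\Map(A,X)=\Hom(A\times J^\bullet,X)$ is the derived mapping space. Monomorphisms $A\subset B$ induce Kan fibrations, so whether a map $A\to X$ extends to $B$ depends only on its homotopy class.

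Let $\cP(\Theta_n)$ be the $\infty$-category of presheaves of spaces. The next result is due to Cisinski and Ara \cite{Cis06,Ara14}. We recall the argument, since we need it for all $S$ and $n$.

\begin{prop}\label{prop:compare}
The model category $\cM(S)$ presents the localization of $\cP(\Theta_n)$ at $S$ and at the projections $\theta\times J\to\theta$. Its weak equivalences are the maps inverted by this localization.
\end{prop}

\begin{proof}
Take the injective model structure on simplicial presheaves, which agrees with the Reedy structure, and localize it at these maps. By induction over cells, $A\times J\to A$ becomes a weak equivalence for every $\Theta_n$-set $A$. Hence the functor $c$ that takes constant simplicial objects inverts $\An(S)$ and is left Quillen.

Let $t$ be the cocontinuous functor in the other direction with $t(\theta\times\Delta^r)=\theta\times J^r$. Since $A\times J^\bullet$ is a cosimplicial frame on $A$, the functor $t$ is left Quillen for the Reedy structure. Since $tc=\id$, it is left Quillen for the localized structure.

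Let $t'$ be the cocontinuous endofunctor with $t'(\theta\times\Delta^r)=\theta\times J^r\times\Delta^r$. The projections $\id\leftarrow t'\to ct$ are weak equivalences on representables. All three functors preserve colimits and monomorphisms, so the projections are weak equivalences on all objects. Thus $c$ is a Quillen equivalence. It creates weak equivalences because all objects are cofibrant.
\end{proof}

\section{Horns vs spines - The results}\label{sec:SpineResults}

Here we state the properties of inner horns and derive Theorem~\ref{A} from them.

\begin{defn}
A \emph{$\Theta_n$-category} is a $\Theta_n$-set in which every inner horn has a filler. An \emph{inner fibration} is a map with the right lifting property against the inner horn inclusions. The \emph{inner anodyne} maps form the saturated class generated by these inclusions.
\end{defn}

A \emph{Segal $\Theta_n$-space} is an object of $\cP(\Theta_n)$ that is local for the spine inclusions. A \emph{Segal equivalence} is a map inverted by the corresponding localization.

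\begin{thm}\label{thm:calculus}
The following hold in $\Theta_n$-sets.
\begin{enumerate}[leftmargin=*]
\item The pushout-product of an inner anodyne map and a monomorphism is inner anodyne.
\item If a monomorphism $v$ is bijective on objects, then $(\{0\}\subset J)\pp v$ is inner anodyne.
\item Inner anodyne maps have right cancellation.
\item Spine inclusions are inner anodyne.
\item Inner anodyne maps are Segal equivalences.
\end{enumerate}
\end{thm}

The proof occupies Section~\ref{sec:SpineProofs}. We first deduce Theorem~\ref{A}.

\begin{thm}\label{thm:model}
There is a cartesian model structure on $\Theta_n$-sets in which
\begin{itemize}[leftmargin=*]
\item the cofibrations are the monomorphisms;
\item the fibrant objects are the $\Theta_n$-categories;
\item the fibrations between fibrant objects are the inner fibrations with the right lifting property against $\{0\}\subset J$.
\end{itemize}
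It is the model structure generated by the spine inclusions, and it presents the Segal $\Theta_n$-spaces that are local for $J\to*$.
\end{thm}

\begin{proof}
Let $S$ be the set of inner horn inclusions, and consider the saturated class generated by $S$ and $\{0\}\subset J$. By Theorem~\ref{thm:calculus}(2) it contains $(\{0\}\subset J)\pp\partial_\theta$ for $\theta\ne*$, and it contains this map for $\theta=*$ by definition. Together with Theorem~\ref{thm:calculus}(1), this shows that the class is closed under pushout-product with all monomorphisms. Hence it equals $\An(S)$.

Since $\{0\}\subset J$ has a retraction, Theorem~\ref{thm:cisinski} gives the stated description of $\cM(S)$. By adjunction, the pullback-hom of a monomorphism and a fibration between fibrant objects is again a fibration between fibrant objects. Such fibrations detect trivial cofibrations \cite[Lemma 7.14]{JT07}, so $\cM(S)$ is cartesian.

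By Theorem~\ref{thm:calculus}(4) and (5), the inner horns and the spines define the same localization of $\cP(\Theta_n)$. The maps $\theta\times\{0\}\subset\theta\times J$ lie in $\An(S)$, so they are inverted as soon as the inner horns and $J\to*$ are. The remaining claims now follow from Proposition~\ref{prop:compare}.
\end{proof}

In particular, $X^A$ is a $\Theta_n$-category for every $\Theta_n$-category $X$ and every $\Theta_n$-set $A$.

\begin{rmk}\label{rmk:strict}
The nerves of strict $n$-categories are the set-valued Segal $\Theta_n$-spaces \cite{Ber02}. By Theorem~\ref{thm:calculus}(4) and (5), they are exactly the $\Theta_n$-sets with unique fillers for inner horns. In particular they are $\Theta_n$-categories.
\end{rmk}

The comparison maps in \cite{OR20} are shown to be inner anodyne by explicit filtrations. For cellular nerves we obtain a general criterion.

\begin{cor}
Let $\cC$ be a strict $n$-category whose only invertible $1$-cells are identities. An inclusion $A\subset N\cC$ is inner anodyne if and only if it is a Segal equivalence.
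\end{cor}

\begin{proof}
One direction is Theorem~\ref{thm:calculus}(5). For the other, factor the inclusion as an inner anodyne map followed by an inner fibration $p$. Every map $J\to N\cC$ is constant, so $p$ is a fibration by Theorem~\ref{thm:model}. It is also a weak equivalence, and the retract argument applies.
\end{proof}

\section{Horns vs spines - The proofs}\label{sec:SpineProofs}

This section contains the proof of Theorem~\ref{thm:calculus}. We first establish the formal properties for a family of horns that is better adapted to products, and then show that it generates the same class as Joyal's horns. Inductions are carried out for all $n$ at once. In $\Theta_0$ there are no horns, and there is nothing to prove.

\begin{defn}
A \emph{wide horn of depth $0$} is a map $\lambda^m_k[\partial_{\theta_1},\dots,\partial_{\theta_m}]$ with $0<k<m$. A \emph{wide horn of depth $d+1$} is a map $\partial^m[f_1,\dots,f_m]$ in which one $f_i$ is a wide horn of depth $d$ and the others are boundary inclusions. We write $\cW_d$ for the saturated class generated by the wide horns of depth at most $d$, and $\cW$ for the one generated by all wide horns.
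\end{defn}

\begin{lem}\label{lem:wide}
Let $j\colon K\subset L$ be a monomorphism of simplicial sets with walls, and let $f_i\colon A_i\subset B_i$ be monomorphisms.
\begin{enumerate}[leftmargin=*]
\item If $j$ is inner anodyne, then $j[f]$ and $K[B]\subset L[B]$ lie in $\cW_0$. If $j$ is a relative cell complex of inner horns, then $j[f]$ is a relative cell complex of wide horns of depth $0$.
\item The classes $\cW_d$ and $\cW$ are closed under pushout-product with monomorphisms.
\item If some $f_i$ lies in $\cW_d$ (resp.\ $\cW$), then $j[f]$ lies in $\cW_{d+1}$ (resp.\ $\cW$).
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may assume $j=\lambda^l_k$ by (L3). By (L4), the map $j[f]$ is an isomorphism or has the form $\lambda^l_k[h_1,\dots,h_l]$. By (L3) again, we may assume that the $h_t$ are boundary inclusions, and we obtain a wide horn. Every simplex outside $\Lambda^l_k$ crosses all standard walls. So $\Lambda^l_k[B]\subset\Delta^l[B]$ is the map $\lambda^l_k[\varnothing\subset E_1,\dots,\varnothing\subset E_l]$, which has just been treated.

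We prove (2) and (3) together by induction on $d$. The statements for $\cW$ then follow by saturation. For (2), it is enough to consider a wide horn of depth $d$ and a boundary inclusion. If $d=0$, their pushout-product has the form $(\lambda^m_k\pp\partial^q)[f]$ by (L1) and (L2), and we apply (1) and Theorem~\ref{thm:joyal}(1). If $d>0$, it has the form $(\partial^m\pp\partial^q)[f]$ with one $f_i$ a wide horn of depth $d-1$, and we apply (3) for $d-1$.

For (3), we reduce to $j=\partial^l$ by (L3), and then to $\partial^l[h_1,\dots,h_l]$ by (L4). One of the $h_t$ lies in $\cW_d$ by (2). Replacing all the $h_t$ with generators produces wide horns of depth at most $d+1$.
\end{proof}

\begin{lem}\label{lem:J}
For $m\ge1$ and $r\ge0$, the map of simplicial sets $(\{0\}\subset J^r)\pp\partial^m$ is inner anodyne. Consequently $(\{0\}\subset J)\pp v$ lies in $\cW$ for every monomorphism $v$ of $\Theta_n$-sets that is bijective on objects.
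\end{lem}

\begin{proof}
The first claim is a case of a result of Stevenson \cite{Ste18b}. The map is a categorical equivalence and is bijective on vertices. Factor it as an inner anodyne map followed by an inner fibration $p$. Then $p$ is an equivalence of quasi-categories that is bijective on vertices, and its target is the nerve of a category. So $p$ lifts isomorphisms and is a trivial fibration. We conclude by the retract argument.

For the second claim, we may take $v=\partial_\theta$ with $\theta=[m;\theta_1,\dots,\theta_m]$ and $m\ge1$. The map in question is then $((\{0\}\subset J)\pp\partial^m)[\partial_{\theta_1},\dots,\partial_{\theta_m}]$, and Lemma~\ref{lem:wide}(1) applies.
\end{proof}

\begin{lem}\label{lem:cancel}
The class $\cW$ has right cancellation.
\end{lem}

\begin{proof}
Let $A\subset B\subset C$, with $A\subset B$ and $A\subset C$ in $\cW$. Both maps are bijective on objects, hence so is $B\subset C$. Let $p\colon X\to Y$ have the right lifting property against $\cW$, and consider a lifting problem given by $b\colon B\to X$ and $c\colon C\to Y$.

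Choose $h\colon C\to X$ over $c$ that agrees with $b$ on $A$. By Lemma~\ref{lem:wide}(2) there is a homotopy $B\times J\to X$ from $h|_B$ to $b$ that is constant on $A$ and lies over the constant homotopy in $Y$. By Lemma~\ref{lem:J} it extends to a homotopy $C\times J\to X$ that starts at $h$ and lies over the constant homotopy. The other end of this homotopy solves the lifting problem. By the small object argument, $B\subset C$ lies in $\cW$.
\end{proof}

A wide horn of depth $0$ omits all the shuffles of $\theta_k\times\theta_{k+1}$, whereas one of Joyal's horns omits a single shuffle. The next lemma accounts for the difference. For a shuffle $\sigma$ of $P=\theta\times\theta'$, let $P^\sigma$ be the union of $\partial P$ and all the other shuffles. The only non-degenerate cell of $P$ that is missing from $P^\sigma$ is $\sigma$.

\begin{lem}\label{lem:shuffle}
For every shuffle $\sigma$, the inclusion $\partial P\subset P^\sigma$ is a relative cell complex of wide horns of depth $0$.
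\end{lem}

\begin{proof}
Write $P=(\Delta^p\times\Delta^q)[a,b]$ and identify shuffles with lattice paths. The \emph{distance} of a path $\tau$ from $\sigma$ is the number of unit squares lying between them. Enumerate the paths as $\tau_1,\dots,\tau_N=\sigma$ by non-increasing distance. Let $K_r$ be the union of $\tau_1,\dots,\tau_r$ and the domain $K_0$ of $\partial^p\pp\partial^q$.

Each corner of a path $\tau$ determines a unit square, across which the corner can be flipped. Let $R(\tau)$ be the set of corners whose square lies between $\tau$ and $\sigma$. This is a set of inner vertices of $\tau$, and it is non-empty if $\tau\ne\sigma$. It contains no two consecutive vertices. Indeed, their squares would lie in the same row or column and on opposite sides of $\tau$, whereas $\sigma$ crosses that row or column only once.

The paths that contain a given interior simplex $s$ are obtained by choosing one of the two ways around each diagonal step of $s$. Exactly one of them is farthest from $\sigma$, namely the one that passes each of these squares on the side opposite to $\sigma$. Hence the simplices of $\tau_r$ that are not in $K_{r-1}$ are exactly those obtained by deleting a subset of $R(\tau_r)$.

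For $r<N$, fix a vertex $k\in R(\tau_r)$. Pair each new simplex containing $k$ with its face opposite to $k$, and attach the pairs in order of increasing dimension. Each pair is attached along an inner horn. So $j\colon K_0\subset K_{N-1}$ is a finite composite of pushouts of inner horns. Finally, $\partial P\subset P^\sigma$ is a pushout of $j[\partial_a,\partial_b]$, and Lemma~\ref{lem:wide}(1) applies.
\end{proof}

\begin{prop}\label{prop:same}
The class $\cW$ is the class of inner anodyne maps.
\end{prop}

\begin{proof}
Let $\kappa$ be the hyperface of $\theta=[m;\theta_1,\dots,\theta_m]$ determined by $0<k<m$ and a shuffle $\sigma$ of $P=\theta_k\times\theta_{k+1}$. Let $H\subset\theta$ be the wide horn $\lambda^m_k[\partial_{\theta_1},\dots,\partial_{\theta_m}]$. The non-degenerate cells missing from $H$ are $\theta$ and the cells over $d^k$ whose labels are the $\theta_i$ for $i\ne k,k+1$ and a non-degenerate cell of $P$ outside $\partial P$. Hence $H\subset\Lambda^\kappa\theta$, and this inclusion is a pushout of
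\[u=\partial^{m-1}[\partial_{\theta_1},\dots,(\partial P\subset P^\sigma),\dots,\partial_{\theta_m}].\]

By Lemmas~\ref{lem:shuffle} and~\ref{lem:wide}(3), the map $u$ lies in $\cW$. So $\Lambda^\kappa\theta\subset\theta$ lies in $\cW$ by Lemma~\ref{lem:cancel}. The remaining inner horns lie in $\cW$ by induction, using \eqref{eq:vertical} and Lemma~\ref{lem:wide}(3).

Conversely, \eqref{eq:vertical} and (L3) show that $\partial^m[f_1,\dots,f_m]$ is inner anodyne whenever one of the $f_i$ is. It therefore suffices to show that the wide horns $H\subset\theta$ of depth $0$ are inner anodyne, which we do by induction on $\dim\theta$. Choose any shuffle $\sigma$. The top cell of each wide horn occurring in Lemma~\ref{lem:shuffle} is a non-degenerate cell of $P$, so its dimension is at most $\dim\theta_k+\dim\theta_{k+1}<\dim\theta$. By induction $\partial P\subset P^\sigma$ is inner anodyne. Hence so are $u$ and the composite $H\subset\Lambda^\kappa\theta\subset\theta$.
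\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:calculus}]
Parts (1), (2) and (3) follow from Proposition~\ref{prop:same} and Lemmas~\ref{lem:wide}, \ref{lem:J} and~\ref{lem:cancel}.

For (4), factor the spine inclusion as $I_\theta\subset I_m[\theta_1,\dots,\theta_m]\subset\theta$. The first map is a wedge of suspensions of smaller spine inclusions, so it lies in $\cW$ by induction and Lemma~\ref{lem:wide}(3). The second map lies in $\cW$ by Lemma~\ref{lem:wide}(1).

We prove (5) in five steps. The first two go back to Rezk \cite{Rez10}. We use freely that pushouts along monomorphisms, coproducts and filtered colimits of $\Theta_n$-sets are also colimits in $\cP(\Theta_n)$. The formula for $L[B]$ makes sense for presheaves of spaces $B_i$, and it preserves weakly contractible colimits in each of them.

\emph{Step 1: suspension preserves Segal equivalences.} As a functor to objects under $\partial\Delta^1$, it preserves colimits, and it sends spine inclusions to spine inclusions.

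\emph{Step 2: $I_m[B_1,\dots,B_m]\subset\Delta^m[B_1,\dots,B_m]$ is a Segal equivalence.} Every presheaf is a weakly contractible colimit of representables and $\varnothing$, so we may assume that each $B_i$ is one of these. If some $B_i$ is empty, the map is a coproduct of two such maps with smaller $m$. If all are representable, both sides receive a Segal equivalence from the spine.

\emph{Step 3: if $K\subset L$ is inner anodyne, then $K[B]\subset L[B]$ is a Segal equivalence.} The monomorphisms that have this property for all walls and labels form a saturated class with right cancellation. It contains the spine inclusions by Step 2 and (L4), so Theorem~\ref{thm:joyal}(1) applies.

\emph{Step 4: let $A\to A'$ be a map whose product with every $\Theta_{n-1}$-set is a Segal equivalence. Then $L[A,B]\to L[A',B]$ is a Segal equivalence.} By induction over the skeleta of $L$, we may assume that $L$ is a simplex. By (L4) and Step 2, the map is then equivalent to a wedge of identities and at most one map $\Sigma(A\times E)\to\Sigma(A'\times E)$. We conclude by Step 1.

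\emph{Step 5: wide horns are Segal equivalences.} We use induction on the depth. Write the wide horn as in (L5), where $U\subset V$ is $\lambda^m_k$ if the depth is $0$, and is the wide horn of depth $d$ among the labels if the depth is $d+1$. In the latter case every product of $U\subset V$ with an object lies in $\cW_d$ by Lemma~\ref{lem:wide}(2), so it is a Segal equivalence by induction. By Step 3 or Step 4, and by gluing, both $T(U)\to T(V)$ and $D(U)\to D(V)$ are Segal equivalences. Hence so is the wide horn.
\end{proof}

\section{Horns vs equivalences - The results}\label{sec:EqResults}

We now turn to invertibility. For $0\le k<n$, let $e_k\colon D_k\subset\Sigma^kJ$ be the $k$-fold suspension of $\{0\}\subset J$. Its target is the nerve of the walking $(k+1)$-isomorphism.

\begin{defn}[\cite{Ara14}]
The \emph{model structure for $n$-quasi-categories} is generated by the spine inclusions and the maps $e_k$. Its fibrant objects are the \emph{$n$-quasi-categories}. We call its weak equivalences \emph{equivalences}.
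\end{defn}

This is a left Bousfield localization of the model structure of Theorem~\ref{thm:model}. By Proposition~\ref{prop:compare}, it presents the Segal $\Theta_n$-spaces that are local for all the $e_k$. These are Rezk's complete Segal $\Theta_n$-spaces, and they are what we mean by \emph{$(\infty,n)$-categories}. For $n=\infty$ this is the inductive notion used in \cite{Lou22}. We do not consider coinductive variants.

Every outer hyperface $\kappa$ of $\theta$ is a section of a degeneracy $\theta\to\bar\theta$, which collapses the leaf that $\kappa$ deletes. Explicitly, if $\kappa$ is the face over $d^0$ or $d^m$, this degeneracy lies over $s^0$ or $s^{m-1}$ respectively. If $\kappa$ is of type (a), it is induced by $\theta_i\to\bar\theta_i$.

\begin{defn}
Let $r\ge1$.
\begin{itemize}[leftmargin=*]
\item A cell $D_r\to X$ is \emph{invertible} if it extends along $D_r=\Sigma^{r-1}\Delta^1\subset\Sigma^{r-1}J$.
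\item A cell $D_r\to A$ is \emph{collapsed} by a map $A\to\bar A$ if its image is degenerate.
\item An outer horn $\Lambda^\kappa\theta\to X$ is \emph{special} if it sends all cells collapsed by $\Lambda^\kappa\theta\to\bar\theta$ to invertible cells.
\end{itemize}
\end{defn}

Degenerate cells are invertible. So the condition only concerns the cell given by the deleted leaf and its whiskerings, as far as they lie in the horn. For $n=1$ we recover the usual special outer horns. The following is Theorem~\ref{B}.

\begin{thm}\label{thm:special}
A $\Theta_n$-set is an $n$-quasi-category if and only if it has fillers for all inner horns and all special outer horns.
\end{thm}

\begin{ex}
For $n\ge2$ the second condition cannot be dropped. The nerve $\Sigma J$ of the walking $2$-isomorphism $\alpha\colon f\cong f'$ is a $\Theta_n$-category by Remark~\ref{rmk:strict}. Consider the outer horn of $[2;\Delta^1,*]$ that omits the face with label $\{1\}\subset\Delta^1$. A map from this horn to a strict nerve consists of a $2$-cell, a $1$-cell $g$ by which it can be whiskered, and a second $2$-cell with the same source as the whiskering. There is a filler only if the second $2$-cell equals the whiskering. The choice $\alpha$, $g=\id$ and $\id_f$ gives a special horn in $\Sigma J$ with no filler.
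\end{ex}

\begin{cor}\label{cor:complicial}
The following are equivalent to the $\infty$-category of $(\infty,n)$-categories, and hence to the one presented by saturated $n$-complicial sets:
\begin{enumerate}[leftmargin=*]
\item the localization of the category of $\Theta_n$-categories at the equivalences;
\item the localization of the category of $\Theta_n$-categories with fillers for special outer horns at the $J$-homotopy equivalences.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:special}, the second category consists of the fibrant objects of the model structure for $n$-quasi-categories. It is contained in the first. A functorial fibrant replacement shows that both have the same localization as the whole model category. By \cite{Lou22}, saturated $n$-complicial sets and complete Segal $\Theta_n$-spaces have the same homotopy theory for all $n\le\infty$.
\end{proof}

We end with the truncated version of Joyal's definition, in the form given in \cite{Lei02}.

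\begin{defn}
Let $n<\infty$. A \emph{weak $n$-category} is a $\Theta_n$-category in which every inner horn $\Lambda^\kappa\theta$ with $\theta$ of height $n$ has a unique filler. An \emph{$(n,n)$-category} is an $(\infty,n)$-category $Z$ for which $\Map(D_n,Z)\to\Map(\partial D_n,Z)$ has homotopy discrete fibres.
\end{defn}

The following is Theorem~\ref{C}.

\begin{thm}\label{thm:truncated}
For $n<\infty$, the localization of the category of weak $n$-categories at the equivalences is the $\infty$-category of $(n,n)$-categories.
\end{thm}

\section{Horns vs equivalences - The proofs}

We prove the two implications of Theorem~\ref{thm:special}, and then Theorem~\ref{thm:truncated}.

\begin{prop}\label{prop:if}
A $\Theta_n$-category $X$ with fillers for special outer horns is an $n$-quasi-category.
\end{prop}

\begin{proof}
The model structure for $n$-quasi-categories is generated by the inner horns and the $e_k$ with $0<k<n$. By Theorems~\ref{thm:cisinski} and~\ref{thm:calculus}, it is enough to extend maps to $X$ along
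\[e_k\pp\partial^r=(\partial^1\pp\partial^r)[e_{k-1}]\qquad(0<k<n,\ r\ge0).\]
By (L3), this map is a composite of pushouts of maps $\partial^l[e_{k-1}]$, where $\Delta^l$ carries a single non-constant wall. For $l=1$ we obtain $e_k$, which has a retraction. So assume $l\ge2$.

Let $J_q\subset J$ be the image of the $q$-simplex $0101\cdots$. Then $J_0=\{0\}$, the union of the $J_q$ is $J$, and $J_{q-1}\subset J_q$ is a pushout of $\lambda^q_0$. Put
\[U_q=\partial\Delta^l[\Sigma^{k-1}J]\cup\Delta^l[\Sigma^{k-1}J_q].\]
We have to extend a map $U_0\to X$ to the union of the $U_q$. The inclusion $U_{q-1}\subset U_q$ is a pushout of $\partial^l[\Sigma^{k-1}\lambda^q_0]$, which is an outer horn of the tree $[l;*,\dots,\Sigma^{k-1}\Delta^q,\dots,*]$.

A non-degenerate collapsed cell of this horn lies over an edge of $\Delta^l$ that crosses the wall, and its label is $\Sigma^{k-1}(01)$. Since $l\ge2$, this edge belongs to $\partial\Delta^l$. So the copy of $\Sigma^kJ$ lying over it is contained in $U_0$, and it exhibits the image of the cell in $X$ as invertible. Thus all the horns that we need to fill are special.
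\end{proof}

For the converse, we show that an outer horn becomes equivalent to $\bar\theta$ once its collapsed cells are inverted.

\begin{defn}
A map $q\colon A\to\bar A$ of $\Theta_n$-sets is a \emph{localization} if, for every $n$-quasi-category $X$, the map $\Map(\bar A,X)\to\Map(A,X)$ is up to homotopy an inclusion of components, and its image contains every map that sends the cells collapsed by $q$ to invertible cells. It is a \emph{stable localization} if $q\times E$ is a localization for every $\Theta_n$-set $E$.
\end{defn}

\begin{lem}\label{lem:loc}
The following hold.
\begin{enumerate}[leftmargin=*]
\item Localizations and stable localizations are closed under coproducts, sequential unions, and pushouts in which one leg is a monomorphism on both sources and targets. A map is a stable localization if its product with every representable is a localization.
\item If $q'\to q$ is a map of arrows whose components are equivalences and $q'$ is a localization, then so is $q$.
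\item Let $n\ge2$, and let $A\to\bar A$ be a stable localization of $\Theta_{n-1}$-sets. Then $L[A,B]\to L[\bar A,B]$ is a stable localization, for all $L$ and $B$.
\end{enumerate}
\end{lem}

\begin{proof}
A map of arrows sends collapsed cells to collapsed cells. This gives (2). The functor $\Map(-,X)$ turns the colimits in (1) into homotopy limits. A limit of inclusions of components is an inclusion of components, and a point lies in its image if all its projections lie in the respective images. This gives the first claim of (1), and the second follows by induction over the skeleta of $E$.

For (3), we first show that $\Sigma$ preserves localizations. As a functor to $\Theta_n$-sets under $\partial\Delta^1$, it preserves colimits and monomorphisms. It preserves equivalences, because its extension to presheaves of spaces preserves the spine inclusions and sends $e_k$ to $e_{k+1}$. So it is left Quillen. Write $X(x,y)$ for the value of its right adjoint on an $n$-quasi-category $X$ with objects $x,y$.

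The fibre of $\Map(\Sigma A,X)\to\Map(\partial\Delta^1,X)$ over $(x,y)$ is then equivalent to $\Map(A,X(x,y))$. A cell of $X(x,y)$ is invertible exactly when the corresponding cell of $X$ is, and suspensions of collapsed cells are collapsed. So $\Sigma$ preserves localizations.

By (1) and skeletal induction, it suffices to show that $L[A,B]\to L[\bar A,B]$ is a localization when $L$ is a simplex. By (L4), (2) and Lemma~\ref{lem:wide}(1), we may replace the simplex with its spine. The map becomes a wedge of identities and at most one map $\Sigma(A\times E)\to\Sigma(\bar A\times E)$, so it is a localization. Stability follows from (1), because by (L2) the product with a representable is a map of the same form.
\end{proof}

\begin{lem}\label{lem:base}
Let $m\ge1$, and let $K$ be $\Lambda^m_0$ or $\Delta^m$, with walls pulled back along $s^0\colon\Delta^m\to\Delta^{m-1}$. Then $K[B]\to\Delta^{m-1}[B]$ is a stable localization, for all labels $B$.
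\end{lem}

\begin{proof}
For $K=\Lambda^1_0$ the map is an isomorphism, so assume that $K$ contains the edge $01$. By (L2) and Lemma~\ref{lem:loc}(1), it is enough to show that
\[(K\times\Delta^q)[B]\to(\Delta^{m-1}\times\Delta^q)[B]\]
is a localization, for arbitrary walls on $\Delta^{m-1}\times\Delta^q$ and arbitrary labels.

Let $K'$ be obtained from $K\times\Delta^q$ by gluing a copy of $J$ along each edge $01\times\{v\}$. The map $K\amalg_{\Delta^1}J\to\Delta^{m-1}$ is a categorical equivalence. For $K=\Delta^m$ one sees this on spines, and for $K=\Lambda^m_0$ it then follows from Theorem~\ref{thm:joyal}(4). By Theorem~\ref{thm:joyal}(2) and (3), the map $K'\to\Delta^{m-1}\times\Delta^q$ is therefore a categorical equivalence as well.

The functor $(-)[B]$ on simplicial sets over $\Delta^{m-1}\times\Delta^q$ preserves colimits and monomorphisms. It preserves inner anodyne maps by Lemma~\ref{lem:wide}(1). It sends $\{0\}\subset J$ to itself, since no simplex of $J$ crosses a wall. So its right adjoint preserves fibrations between fibrant objects, and it is left Quillen \cite[Proposition 7.15]{JT07}. Hence $K'[B]\to(\Delta^{m-1}\times\Delta^q)[B]$ is an equivalence.

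Now $K'[B]$ is obtained from $(K\times\Delta^q)[B]$ by gluing copies of $J$ along collapsed edges. We conclude by Theorem~\ref{thm:joyal}(3), applied to the underlying quasi-category of $X$.
\end{proof}

\begin{prop}\label{prop:onlyif}
For every outer hyperface $\kappa$ of $\theta$, the maps $\theta\to\bar\theta$ and $\Lambda^\kappa\theta\to\bar\theta$ are stable localizations.
\end{prop}

\begin{proof}
We use induction on $\dim\theta$. If $\kappa$ is the face over $d^0$, the horn inclusion is $\lambda^m_0[\partial_{\theta_2},\dots,\partial_{\theta_m}]$, where the first standard wall is omitted. In this case let $U\subset V\to\bar V$ denote $\Lambda^m_0\subset\Delta^m\to\Delta^{m-1}$. The face over $d^m$ is treated symmetrically. If $\kappa$ is of type (a), the horn inclusion is \eqref{eq:vertical}, and we let $U\subset V\to\bar V$ denote $\Lambda^{\kappa_i}\theta_i\subset\theta_i\to\bar\theta_i$.

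In either case, with the notation of (L5),
\[\theta=T(V),\qquad\Lambda^\kappa\theta=D(V)\amalg_{D(U)}T(U),\qquad\bar\theta=T(\bar V)=D(\bar V)\amalg_{D(\bar V)}T(\bar V).\]
The functor $T$, and each of the labelled simplicial sets from which $D$ is glued, sends $U\to\bar V$ and $V\to\bar V$ to stable localizations. This is Lemma~\ref{lem:base} in the first case. In the second case it follows from the inductive hypothesis and Lemma~\ref{lem:loc}(3). By Lemma~\ref{lem:loc}(1) the same is true of $D$, and then of the displayed pushout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
One implication is Proposition~\ref{prop:if}. Conversely, an $n$-quasi-category $X$ is a $\Theta_n$-category by Theorem~\ref{thm:model}. By Proposition~\ref{prop:onlyif}, a special outer horn $\Lambda^\kappa\theta\to X$ is homotopic to a composite $\Lambda^\kappa\theta\subset\theta\to\bar\theta\to X$. This composite extends to $\theta$, and hence so does the given horn.
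\end{proof}

From now on $n$ is finite. We use the standard description of completion \cite{Rez01,GH15,Hau18}: the map from a Segal $\Theta_n$-space to its completion is essentially surjective, and on each hom-object it is the completion of a Segal $\Theta_{n-1}$-space. By induction, every space of $n$-cells with fixed boundary in the completion is equivalent to such a space in the original object.

\begin{lem}\label{lem:discrete}
A weak $n$-category $X$ represents an $(n,n)$-category.
\end{lem}

\begin{proof}
Let $j=\partial^1\pp(\{0\}\subset J^r)$, with the wall given by the first factor. Then
\[\partial_{D_n}\pp(\{0\}\subset J^r)=j[\partial_{D_{n-1}}].\]
By Lemma~\ref{lem:J}, (L3) and (L4), this map lies in the saturated class generated by the inner wide horns $\lambda^l_k[\partial_*,\dots,\partial_{D_{n-1}},\dots,\partial_*]$. In each of them, one of any two adjacent labels is $*$. So each omits only one hyperface, and is an inner horn on a tree of height $n$.

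Hence maps to $X$ extend uniquely along $\partial_{D_n}\pp(\{0\}\subset J^r)$. This says that every simplex in a fibre of $\Map(D_n,X)\to\Map(\partial D_n,X)$ is determined by its first vertex, so these fibres are discrete. The $(\infty,n)$-category represented by $X$ is the completion of the Segal $\Theta_n$-space $\theta\mapsto\Map(\theta,X)$, and the claim follows.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $Y$ be an $n$-quasi-category that represents an $(n,n)$-category. There is a trivial fibration $Y\to hY$, natural in $Y$, whose target is a weak $n$-category.
\end{lem}

\begin{proof}
We first show that $\Map(\varphi,Y)\to\Map(\partial\varphi,Y)$ has homotopy discrete fibres for every tree $\varphi$ of height $n$, by induction on $\dim\varphi$. For $\varphi=D_n$ this is the hypothesis. Any other $\varphi$ has an inner hyperface $\kappa$, which again has height $n$. Consider
\[\Map(\varphi,Y)\to\Map(\partial\varphi,Y)\to\Map(\Lambda^\kappa\varphi,Y).\]
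The composite is a homotopy equivalence. The second map has homotopy discrete fibres by induction, since $\Lambda^\kappa\varphi\subset\partial\varphi$ is a pushout of $\partial_\kappa$. So the first map has homotopy discrete fibres too.

For a tree $\theta$, let $\theta^{<}\subset\theta$ be generated by the cells of height less than $n$, and for $A\subset\theta$ put $A^{<}=A\cap\theta^{<}$. Then $A$ is obtained from $A^{<}$ by attaching cells of height $n$. So $\Map(A,Y)\to\Map(A^{<},Y)$ has homotopy discrete fibres.

Declare two cells $\theta\to Y$ equivalent if they are $J$-homotopic relative to $\theta^{<}$. This is an equivalence relation compatible with the action of $\Theta_n$. Let $hY$ be the quotient.

To see that $Y\to hY$ is a trivial fibration, let $b\colon\partial\theta\to Y$ and $x\colon\theta\to Y$ be such that $b$ and $x|_{\partial\theta}$ agree in $hY$. If $\theta$ has height less than $n$, then $b=x|_{\partial\theta}$. Otherwise $\theta^{<}\subset\partial\theta$, and $b$ and $x$ agree on $\theta^{<}$. For $A\subset\partial\theta$, let $F(A)$ be the fibre of $\Map(A,Y)\to\Map(A^{<},Y)$ over their common restriction. The functor $F$ sends unions to homotopy pullbacks and has homotopy discrete values. So $\pi_0F(\partial\theta)$ injects into the product of the sets $\pi_0F(\varphi)$, where $\varphi$ runs over the proper faces of $\theta$. It follows that $b$ is homotopic to $x|_{\partial\theta}$ relative to $\theta^{<}$. Extending the homotopy gives a cell equivalent to $x$ with boundary $b$, as required.

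In particular $hY$ is a retract of $Y$, and so it is a $\Theta_n$-category. Consider two fillers of an inner horn $\Lambda^\kappa\theta\to hY$, with $\theta$ of height $n$. Lift the horn to $Y$, and then lift both fillers to fillers of the lifted horn. The two lifts are homotopic relative to $\Lambda^\kappa\theta$, because the horn inclusion is a trivial cofibration. Since $\theta$ and $\kappa$ have height $n$, the horn contains $\theta^{<}$. So the two fillers are equal in $hY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:truncated}]
Let $\cC$ be the full subcategory of $\Theta_n$-sets that represent $(n,n)$-categories. It is closed under equivalences in the model structure for $n$-quasi-categories. So its localization is the corresponding full subcategory of the $\infty$-category of $(\infty,n)$-categories.

By Lemma~\ref{lem:discrete}, the category $\cC$ contains the weak $n$-categories. Let $R$ be a functorial fibrant replacement. By Lemma~\ref{lem:quotient}, the functor $hR$ takes $\cC$ to weak $n$-categories and comes with a natural equivalence $A\to RA\to hRA$. It therefore induces an inverse to the inclusion after localization.
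\end{proof}

\begin{thebibliography}{Mae21}

\bibitem[Ara14]{Ara14} D.~Ara, \emph{Higher quasi-categories vs higher Rezk spaces}, J. K-Theory 14 (2014), 701--749.

\bibitem[Ber02]{Ber02} C.~Berger, \emph{A cellular nerve for higher categories}, Adv. Math. 169 (2002), 118--175.

\bibitem[BR13]{BR13} J.~Bergner and C.~Rezk, \emph{Reedy categories and the $\Theta$-construction}, Math. Z. 274 (2013), 499--514.

\bibitem[Cam20]{Cam20} A.~Campbell, \emph{A homotopy coherent cellular nerve for bicategories}, Adv. Math. 368 (2020).

\bibitem[Cis06]{Cis06} D.-C.~Cisinski, \emph{Les pr\'efaisceaux comme mod\`eles des types d'homotopie}, Ast\'erisque 308 (2006).

\bibitem[Cis19]{Cis19} D.-C.~Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge University Press, 2019.

\bibitem[GH15]{GH15} D.~Gepner and R.~Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. 279 (2015), 575--716.

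\bibitem[Gin12]{Gin12} H.~Gindi, \emph{A homotopy theory of weak $\omega$-categories}, preprint, 2012.

\bibitem[Gin21]{Gin21} H.~Gindi, \emph{Coherent nerves for higher quasicategories}, Theory Appl. Categ. 37 (2021).

\bibitem[Hau18]{Hau18} R.~Haugseng, \emph{On the equivalence between $\Theta_n$-spaces and iterated Segal spaces}, Proc. Amer. Math. Soc. 146 (2018), 1401--1415.

\bibitem[Joy97]{Joy97} A.~Joyal, \emph{Disks, duality and $\Theta$-categories}, preprint, 1997.

\bibitem[Joy02]{Joy02} A.~Joyal, \emph{Quasi-categories and Kan complexes}, J. Pure Appl. Algebra 175 (2002), 207--222.

\bibitem[Joy08]{Joy08} A.~Joyal, \emph{The theory of quasi-categories and its applications}, CRM Quaderns 45, 2008.

\bibitem[JT07]{JT07} A.~Joyal and M.~Tierney, \emph{Quasi-categories vs Segal spaces}, Contemp. Math. 431 (2007), 277--326.

\bibitem[Lei02]{Lei02} T.~Leinster, \emph{A survey of definitions of $n$-category}, Theory Appl. Categ. 10 (2002), 1--70.

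\bibitem[Lou22]{Lou22} F.~Loubaton, \emph{The complicial model of $(\infty,\omega)$-categories}, arXiv:2207.08504.

\bibitem[Mae20]{Mae20} Y.~Maehara, \emph{Inner horns for $2$-quasi-categories}, Adv. Math. 363 (2020).

\bibitem[Mae21]{Mae21} Y.~Maehara, \emph{The Gray tensor product for $2$-quasi-categories}, Adv. Math. 377 (2021).

\bibitem[Our10]{Our10} D.~Oury, \emph{Duality for Joyal's category $\Theta$ and homotopy concepts for $\Theta_2$-sets}, Ph.D. thesis, Macquarie University, 2010.

\bibitem[OR20]{OR20} V.~Ozornova and M.~Rovelli, \emph{Fundamental pushouts of $n$-complicial sets}, arXiv:2005.05844.

\bibitem[Rez01]{Rez01} C.~Rezk, \emph{A model for the homotopy theory of homotopy theory}, Trans. Amer. Math. Soc. 353 (2001), 973--1007.

\bibitem[Rez10]{Rez10} C.~Rezk, \emph{A Cartesian presentation of weak $n$-categories}, Geom. Topol. 14 (2010), 521--571.

\bibitem[Ste18a]{Ste18a} D.~Stevenson, \emph{Stability for inner fibrations revisited}, Theory Appl. Categ. 33 (2018), 523--536.

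\bibitem[Ste18b]{Ste18b} D.~Stevenson, \emph{Notes on the Joyal model structure}, preprint, 2018.

\end{thebibliography}

\end{document}
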